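\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\EFF}{\mathbb{EFF}}
\newcommand{\Eff}{\mathcal{E}\!f\!f}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\pair}[1]{\langle #1 \rangle}

\title{Propositional realizability is not axiomatisable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the propositional logic of Kleene's realizability is undecidable and has no recursive axiomatisation: it is $\Pi^0_3$-hard. This is the logic of the subobject classifier of the effective topos, and also that of the univalent type of propositions in van den Berg's path category $\EFF$. The proof assigns to every finite system of tiles a propositional formula which is realizable precisely when the tiles admit no computable tiling of the quarter plane. It applies to all the usual definitions of a realizable propositional formula at once. It follows that no effectively presented type theory is complete for $\EFF$, even for statements built from propositional variables and connectives alone.
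\end{abstract}

\maketitle

\section{Introduction}

Realizability is our main source of models for impredicative type theories. In \cite{vdberg} van den Berg showed that it also gives a univalent type of propositions. He constructed a path category $\EFF$ whose homotopy category is Hyland's effective topos $\Eff$ \cite{hyland}, and which models a version of the Calculus of Constructions in which Prop is univalent. He also observed that the propositions of this model obey exactly the internal logic of $\Eff$. The higher-dimensional versions of $\Eff$ which have appeared since \cite{awodeyemmenegger,maruyama} are designed to have $\Eff$ as their category of sets, so this logic remains the one we have to understand.

What, then, is true of the propositions in these models? The simplest statements one can make about them have the form
\[ \Pi p_1, \ldots, p_k : {\rm Prop}. \ \varphi(p_1, \ldots, p_k), \]
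with $\varphi$ a formula of propositional logic. One would hope to be able to decide which of these hold, or at least to list axioms from which they all follow.

This question is much older than the effective topos. Every theorem of intuitionistic propositional logic is realizable in the sense of Kleene \cite{kleene}, and Kleene conjectured the converse. Rose refuted this in 1953 \cite{rose}. A transparent counterexample, due to Ceitin, is
\[ \lnot (p_1 \land p_2) \land (\lnot p_1 \to q_1 \lor q_2) \land (\lnot p_2 \to q_1 \lor q_2) \ \to \ \bigvee_{i,j} (\lnot p_i \to q_j). \]
To realize it, one runs the realizers of the two implications in parallel and uses whichever answers first. Many more examples were found, and Varpakhovskii proposed a calculus to account for them; all this is surveyed in \cite{plisko09}. But as far as I know it has remained open whether the realizable propositional formulas form a decidable set, and whether they can be recursively axiomatised.

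There are two closely related negative results. Plisko proved that the \emph{predicate} logic of realizability is not arithmetical \cite{plisko77}. His proof uses quantifiers to describe a model of arithmetic, which realizability then forces to be standard. More recently, Almeida and Knudstorp \cite{almeidaknudstorp} used tilings to show that Medvedev's logic of finite problems is undecidable, and the idea of trying tilings on a logic of problems is theirs. (I cite their preprint from memory, and use none of its results.) Neither argument carries over as it stands. We have no quantifiers. And unlike Medvedev's solutions, realizers are partial functions on an infinite domain, so they cannot be tabulated and may diverge on any input we are not entitled to give them.

This paper answers both questions in the negative. For every tile system $\TT$ we will write down a propositional formula $\varphi_\TT$ such that
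\begin{center}
$\varphi_\TT$ is realizable if and only if $\TT$ has no computable tiling.
\end{center}
It follows that the propositional logic of realizability is $\Pi^0_3$-hard. So neither it nor its complement is recursively enumerable.

The formula $\varphi_\TT$ is an implication, and the main task is to extract a tiling from a realizer of its premise. This takes three steps. First, a variation on Ceitin's formula allows us to assume that we are in one distinguished situation, provided that our output is also correct in all the others. This takes care of divergence. Secondly, the argument behind the Kreisel--Lacombe--Shoenfield--Ceitin continuity theorem \cite{kls} extracts finitely many candidate witnesses from a realizer of a formula of the shape $(A \to B \lor C) \to B' \lor C'$. This replaces the existential quantifier. These candidates are not yet of any use, since we may not be entitled to compute with them. The third step merges them into a single witness with which we can keep computing.

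Two caveats are in order. The result is a lower bound, and I do not know the exact complexity of the logic. Also, the metatheory is classical throughout. No knowledge of toposes or path categories is needed after Section 2: the proofs use only elementary recursion theory and the standard coding of Turing machines by tiles.

\section{Propositions in $\EFF$ and in realizability}

We write $e \cdot x$ for the result of running the program with index $e$ on the input $x$, and $\pair{x,y}$ for a computable bijective pairing. By $\K x$ we mean an index, computed from $x$, for the constant function with value $x$.

\begin{definition}
A \emph{valuation} $v$ assigns a subset of $\NN$ to every propositional variable. The relation $x \Vdash A$ (``$x$ realizes $A$ under $v$'') is defined as follows:
\begin{itemize}
\item $x \Vdash p$ if $x \in v(p)$, and no number realizes $\bot$.
\item $\pair{x,y} \Vdash A \land B$ if $x \Vdash A$ and $y \Vdash B$.
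\item $\pair{i,x} \Vdash A \lor B$ if $i = 0$ and $x \Vdash A$, or $i = 1$ and $x \Vdash B$.
\item $e \Vdash A \to B$ if for every $x \Vdash A$ the number $e \cdot x$ is defined and realizes $B$.
\end{itemize}
\end{definition}

As usual, $\lnot A$ is $A \to \bot$. It is realized by every number if $A$ has no realizers, and by no number otherwise. Iterated conjunctions are realized by tuples, and iterated disjunctions by a choice of disjunct together with a realizer for it. We will read \emph{every} number as such a choice together with a number, by treating a first component other than $0$ as $1$.

There are several definitions of a realizable propositional formula in the literature. To deal with all of them at once, we isolate a strong way of being realizable and a strong way of failing to be so.

\begin{definition}
A formula $\varphi$ is \emph{valid} if there is one number which realizes it under all valuations. It is \emph{refutable} if there is a sequence of valuations $(v_n)_{n \in \NN}$ such that:
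\begin{enumerate}
\item for each variable $p$ in $\varphi$ the relation $x \in v_n(p)$ is $\Pi^0_1$ in $n$ and $x$, and
\item there is no total computable function $r$ such that, for all $n$, the number $r(n)$ realizes $\varphi$ under $v_n$.
\end{enumerate}
A \emph{realizability logic} is a set of formulas which contains all the valid formulas and none of the refutable ones.
\end{definition}

\begin{proposition}\label{logics}
Each of the following conditions on $\varphi(p_1, \ldots, p_k)$ defines a realizability logic.
\begin{enumerate}
\item The sentence $\forall p_1, \ldots, p_k \in \Omega. \, \varphi$ holds in $\Eff$. Equivalently, the type $\Pi p_1, \ldots, p_k : {\rm Prop}. \, \varphi$ is inhabited in $\EFF$, where disjunction is the truncated sum.
\item There is one number which realizes all closed arithmetical instances of $\varphi$.
\item There is an algorithm which finds a realizer for each closed arithmetical instance of $\varphi$.
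\item The universal closure of every arithmetical instance of $\varphi$ is realizable.
\end{enumerate}
\end{proposition}
\begin{proof}
By the description of $\Omega$ in $\Eff$ (see \cite{vanoosten}), the first condition says that $\varphi$ is valid. Its reformulation in $\EFF$ is explained in Sections 6 and 7 of \cite{vdberg}. The realizers of a closed instance $\varphi(A_1, \ldots, A_k)$ are the realizers of $\varphi$ under the valuation which sends $p_i$ to the set of realizers of $A_i$. So (1) implies (2), and clearly (2) implies (3) and (3) implies (4).

It remains to see that (4) fails if $\varphi$ is refutable. Write $x \in v_n(p)$ as $\forall y \, \theta_p(n,x,y) = 0$ with $\theta_p$ primitive recursive, and substitute $A_p(n) := \exists x \, \forall y \, \theta_p(n,x,y) = 0$ for $p$. From an element of $v_n(p)$ one computes a realizer of $A_p(n)$, and conversely. By induction on $\varphi$ these translations extend to translations, uniform in $n$, between realizers of $\varphi$ under $v_n$ and realizers of the instance at $n$. So a realizer for the universal closure of the instance would give a function $r$ of the forbidden kind.
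\end{proof}

\section{Computable tilings}

\begin{definition}
A \emph{tile system} $\TT = (T, t_0, R_X, R_Y)$ consists of a finite set $T$, an element $t_0 \in T$ and two binary relations on $T$. A \emph{tiling} is a function $\tau: \NN \times \NN \to T$ with $\tau(0,0) = t_0$ such that for all $i$ and $j$
\[ (\tau(i,j), \tau(i+1,j)) \in R_X \quad \mbox{and} \quad (\tau(i,j), \tau(i,j+1)) \in R_Y. \]
\end{definition}

We need the classical coding of computations by tilings with a fixed corner tile (see \cite{bgg}, and \cite{hanf} for machines with an infinite input).

\begin{fact}\label{machines}
Let $M$ be a Turing machine whose one-way infinite tape has a read-only track holding a sequence $\alpha \in 2^\NN$. From $M$ one can compute a tile system whose tilings are the space-time diagrams of the non-halting runs of $M$, with $\alpha$ arbitrary. Each such tiling is Turing equivalent to its $\alpha$.
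\end{fact}

The next proposition is a form of a known result on index sets \cite{cenzerremmel}. Since the proof is short, I include it.

\begin{proposition}\label{sigma3}
For every $\Sigma^0_3$ set $A$ one can compute from $e$ a tile system $\TT_e$, which always has a tiling, and which has a computable tiling if and only if $e \in A$.
\end{proposition}
\begin{proof}
There is a uniformly recursively enumerable family of sets $W_{e,m}$ such that $e \in A$ if and only if $W_{e,m}$ is infinite for some $m$ \cite[Section IV.3]{soare}. Fix $e$, and let $\rho(i,s)$ be the sum of the sizes of $W_{e,0}, \ldots, W_{e,i}$ at stage $s$. Define a partial computable function $\psi$ with values in $\{0,1\}$ as follows. On input $\pair{i,r}$, search for the first stage $s$ at which either $\rho(i,s) > r$, or $\rho(i,s) = r$ and $i \cdot \pair{i,r}$ has halted. In the first case output $0$, and in the second case output a bit different from $i \cdot \pair{i,r}$.

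If $e \notin A$, then for each $i$ the sequence $\rho(i,-)$ has a finite limit $r$. If $i$ is the index of a total function, then $\psi\pair{i,r}$ is defined and differs from $i \cdot \pair{i,r}$. So $\psi$ has no total computable extension.

If $e \in A$, then $\rho(i,-)$ is unbounded for all but finitely many $i$, and for such $i$ the value $\psi\pair{i,r}$ is defined for all $r$. For each of the remaining $i$ it is defined for only finitely many $r$. So the domain of $\psi$ is decidable and $\psi$ has a computable extension in $2^\NN$.

Now apply Fact \ref{machines} to a machine which halts when it finds that $\alpha$ disagrees with $\psi$.
\end{proof}

\section{The formula of a tile system}

By a \emph{line} we mean a column or a row of $\NN \times \NN$. We identify lines with natural numbers, say by coding column $i$ as $2i$ and row $j$ as $2j+1$. The line following $x$ in the same direction is written $x^+$.

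The lines are divided into six \emph{sorts}. Column $0$ is the only line of sort $X_0$, the odd columns have sort $X_1$, and the remaining columns have sort $X_2$. The rows are divided into sorts $Y_0, Y_1, Y_2$ in the same way. If $x$ has sort $a$, then the sort of $x^+$ depends only on $a$, and we call it $a^+$. Note that $a^+ \neq a$ and that there are infinitely many lines of sort $a^+$. We write $a \perp b$ if one of $a, b$ is a sort of columns and the other is a sort of rows. Finally, $R_a$ means $R_X$ if $a$ is a sort of columns and $R_Y$ otherwise.

We use propositional variables $s_a, p_a, l_a, m_a, g_a$ for each sort $a$, and a variable $c^t_{ab} = c^t_{ba}$ for each $t \in T$ and $a \perp b$. If $I$ is a list of one or two sorts, we abbreviate
\[ N_a := \lnot s_a \qquad \mbox{and} \qquad [I]A := \Big( \bigwedge_{b \notin I} N_b \Big) \to A. \]

\begin{definition}
Let $\TT$ be a tile system. The formula $\varphi_\TT$ is $H \to G$, where
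\[ G := \bigvee_a \big( N_a \lor [a] g_a \big) \]
and $H$ is the conjunction of the following formulas.
\begin{align*}
&\mbox{(H1)} && \lnot (s_a \land s_b) && (a \neq b) \\
&\mbox{(H2)} && \lnot \big( \textstyle\bigwedge_a N_a \big) \to N_{X_0} \lor N_{Y_0} \\
&\mbox{(H3)} && p_{X_0} \land p_{Y_0} \land c^{t_0}_{X_0 Y_0} \\
&\mbox{(H4)} && [a]p_a \land [b]p_b \to \textstyle\bigvee_{t \in T} c^t_{ab} && (a \perp b) \\
&\mbox{(H5)} && [a,a^+]l_a \land [a,b]c^t_{ab} \land [a^+,b]c^{t'}_{a^+b} \to N_a \lor N_{a^+} \lor N_b && (a \perp b, \ (t,t') \notin R_a) \\
&\mbox{(H6)} && [a]p_a \land [a^+]p_{a^+} \to l_a \lor m_a \\
&\mbox{(H7)} && l_a \land m_a \to N_a \lor N_{a^+} \\
&\mbox{(H8)} && [a]p_a \land (m_a \to N_a \lor N_{a^+}) \to N_a \lor p_{a^+} \\
&\mbox{(H9)} && [a]p_a \land (l_a \to N_a \lor N_{a^+}) \to N_a \lor g_{a^+}
\end{align*}
Here (H6)--(H9) are included for every sort $a$.
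\end{definition}

When a number is read as a realizer of a disjunction of formulas $N_a$, only the choice of disjunct matters. If the chosen disjunct is $N_a$, we will say that the number \emph{denies} $a$.

\begin{remark}
One should imagine a secret, which is either a single line or nothing at all. The variable $s_a$ says that the secret is a line of sort $a$. A realizer of $p_a$ is a line $x$ with the guarantee that the secret is $x$ if it has sort $a$. Realizers of $l_a$ and $c^t_{ab}$ make the same guarantee for two consecutive lines, and for two lines crossing in a tile $t$. A realizer of $m_a$ makes it for $x$, but rules out $x^+$. The conclusion $G$ asks us to rule out at least one line. If there is a computable tiling, then the premise can be realized without knowing the secret, while the conclusion cannot.
\end{remark}

\section{From computable tilings to refutations}

The aim of this section is to make the previous remark precise.

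\begin{proposition}\label{refutable}
If $\TT$ has a computable tiling, then $\varphi_\TT$ is refutable.
\end{proposition}
\begin{proof}
Let $\tau$ be a computable tiling. For a column $x$ and a row $y$, write $\tau(x,y) = \tau(y,x)$ for the tile where they cross.

Given $n$, let the \emph{secret} $w$ be the line $n \cdot 0$ if this is defined, and put $w = *$ otherwise. Say that a line $x$ \emph{agrees} if $w$ is not a line of the same sort as $x$ other than $x$ itself. We will often use the following observation: if two different lines of sort $a$ both agree, then $w$ does not have sort $a$. Define $v_n$ by
\begin{align*}
v_n(s_a) &= \{ s : n \cdot 0 \mbox{ halts within $s$ steps with a line of sort } a \}, \\
v_n(p_a) &= \{ x \mbox{ of sort } a : x \mbox{ agrees} \}, \\
v_n(l_a) &= \{ x \mbox{ of sort } a : x \mbox{ and } x^+ \mbox{ agree} \}, \\
v_n(m_a) &= \{ x \mbox{ of sort } a : x \mbox{ agrees and } w \neq x^+ \}, \\
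v_n(g_a) &= \{ x \mbox{ of sort } a : w \neq x \}.
\end{align*}
In addition, let $v_n(c^t_{ab})$ consist of the pairs of a line $x$ of sort $a$ and a line $y$ of sort $b$ (coded with the column first) such that both agree and $\tau(x,y) = t$. All these relations are $\Pi^0_1$. Note that $N_a$ is realized precisely when $w$ is not a line of sort $a$.

\emph{Step 1: a realizer $h(n)$ of $H$ under $v_n$ can be computed from $n$.} Any number realizes (H1). For (H2), wait for $n \cdot 0$ and deny a sort among $X_0, Y_0$ which is not that of $w$. This is correct because the premise has no realizers if $w = *$. For (H3), use column $0$ and row $0$, which always agree.

The formulas (H4)--(H9) are implications, and if $w$ is a line, then a realizer of the conclusion can be computed from $w$. Indeed, from $w$ we can find an agreeing line of any given sort, a line of sort $a^+$ different from $w$, and a sort to deny among any two. For (H6), note that an agreeing line $x$ of sort $a$ realizes $l_a$ if $x^+$ agrees, and $m_a$ if it does not. So it suffices to give, for each of these implications, a procedure which on any realizer of the premise
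\begin{itemize}
\item halts if $w = *$, and
\item produces a realizer of the conclusion whenever it halts.
\end{itemize}
For we can then run this procedure in parallel with $n \cdot 0$ and use whichever halts first.

Each procedure begins by unpacking the premises of the form $[I]q$. It applies the given realizer to a tuple of zeros, and continues only if the result is a number which would realize $q$ if $w$ were $*$; this is a decidable condition. If $w = *$, then this step succeeds. Whenever it succeeds, the result realizes $q$ under $v_n$. If $w = *$ or $w$ has a sort in $I$, this is because the tuple of zeros realizes $\bigwedge_{b \notin I} N_b$. Otherwise it is because all the lines involved have sorts in $I$, so that they agree trivially. The procedures then continue as follows.
\begin{itemize}
\item[(H4)] We have agreeing lines $x$ and $y$. Choose the disjunct $t = \tau(x,y)$ and output the pair.
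\item[(H5)] We have agreeing lines $x, x^+, x_1, y_1, x_2, y_2$ with $\tau(x_1,y_1) = t$ and $\tau(x_2,y_2) = t'$. As $\tau$ is a tiling and $(t,t') \notin R_a$, we have $x_1 \neq x$ or $x_2 \neq x^+$ or $y_1 \neq y_2$. Deny $a$, $a^+$ or $b$, accordingly.
\item[(H6)] We have agreeing lines $x$ of sort $a$ and $u$ of sort $a^+$. If $u = x^+$, then $x$ realizes $l_a$. If not, then $w \neq x^+$ because $u$ agrees, so $x$ realizes $m_a$.
\item[(H7)] We have $x \Vdash l_a$ and $x' \Vdash m_a$. If $x \neq x'$, deny $a$. If $x = x'$, then $x^+$ agrees and $w \neq x^+$, so deny $a^+$.
\item[(H8)] We have an agreeing line $x$ and $k \Vdash m_a \to N_a \lor N_{a^+}$. The line $x$ realizes $m_a$ unless $w = x^+$. Compute $k \cdot x$. If it denies $a$, then $w$ does not have sort $a$, so deny $a$. If it denies $a^+$, then $w$ can only have sort $a^+$ if $w = x^+$, so $x^+$ realizes $p_{a^+}$.
\item[(H9)] We have an agreeing line $x$ and $k \Vdash l_a \to N_a \lor N_{a^+}$. The line $x$ realizes $l_a$ if $w = *$, if $w$ has sort $a$, and if $w = x^+$. Compute $k \cdot x$. If it denies $a$, then $w$ does not have sort $a$, so deny $a$. If it denies $a^+$, then $w \neq x^+$, so $x^+$ realizes $g_{a^+}$.
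\end{itemize}

\emph{Step 2: diagonalisation.} Suppose that $r$ is a total computable function such that $r(n)$ realizes $\varphi_\TT$ under $v_n$ for all $n$. Then $r(n) \cdot h(n)$ is defined and realizes $G$ under $v_n$. By the recursion theorem there is an $n$ such that $n \cdot 0$ first computes $r(n) \cdot h(n)$ and then does the following. If the chosen disjunct is $N_a$, it outputs some line of sort $a$. If the chosen disjunct is $[a]g_a$, with realizer $d$, it applies $d$ to a tuple of zeros and outputs the result, provided that this is a line of sort $a$.

If $w = *$, then the tuple of zeros realizes the premise of $[a]g_a$, so in both cases $n \cdot 0$ halts. This is absurd, so $w$ is a line, and it has sort $a$. In the first case this contradicts the fact that $N_a$ is realized. In the second case the tuple of zeros again realizes the premise of $[a]g_a$. So $w$ itself realizes $g_a$, which means that $w \neq w$.
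\end{proof}

\section{Continuity of realizers}

We now turn to the converse. In this section and the next we fix an \emph{arbitrary} valuation and an arbitrary realizer of $H$ under that valuation. We write $h_i$ for the component which realizes the relevant instance of (H$i$). All procedures below have access to these numbers, but not to the valuation.

By (H1) there is at most one sort $a$ for which $s_a$ has a realizer. Let $\mu$ be this sort, and put $\mu = *$ if there is none. We will use the following two facts constantly.
\begin{itemize}
\item A number realizes a disjunction of formulas $N_a$ only if the sort it denies is not $\mu$. Conversely, if $a \neq \mu$, then every number realizes $N_a$.
\item $\K x$ realizes $[I]A$ if $x \Vdash A$, and also, for any $x$, if $\mu$ is a sort outside $I$.
\end{itemize}

The role of (H2) is that we only have to worry about termination when $\mu = *$.

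\begin{lemma}\label{escape}
Suppose there is a procedure such that, for every valuation and every realizer of $H$, it halts if $\mu = *$, and its output realizes $G$ whenever it halts. Then $\varphi_\TT$ is valid.
\end{lemma}
\begin{proof}
Run the procedure in parallel with $h_2 \cdot 0$. If the procedure halts first, return its output. If $h_2 \cdot 0$ halts first and denies $a$, return the disjunct $N_a$ of $G$, with realizer $0$. If $\mu \neq *$, then $0$ realizes the premise of (H2), so $h_2 \cdot 0$ halts and denies a sort other than $\mu$. If $\mu = *$, then the procedure halts, and $N_a$ is realized for every $a$. So we always get an answer, and it is always correct.
\end{proof}

The following lemma is how we will use (H8) and (H9). Its proof is a variation on that of the continuity theorem for effective operations \cite{kls}.

\begin{lemma}\label{continuity}
There is a procedure which takes two different sorts $a, b$, a number $f$ and an index for a partial computable function $\gamma: \NN \to \{a,b\}$. If it halts, it returns a sort $d \in \{a,b\}$, a number $u$ and a finite subset $E$ of the domain of $\gamma$. Whenever
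\[ f \Vdash (A \to N_a \lor N_b) \to B_a \lor B_b \]
for some formulas $A, B_a, B_b$, the following hold.
\begin{enumerate}
\item If $\mu = *$ and $\gamma$ is defined on all realizers of $A$, then the procedure halts.
\item If it returns $(d,u,E)$ and $\mu \in \{*, d\}$, then either $u \Vdash B_d$, or there is a $y \in E$ with $y \Vdash A$ and $\gamma(y) = \mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that computing $\gamma(y)$ takes more than $y$ steps. Using the recursion theorem, compute an index $k$ which behaves as follows. On input $y$, it runs $\gamma(y)$ and $f \cdot k$ in parallel. If $\gamma(y)$ halts strictly first, then $k \cdot y$ denies $\gamma(y)$. If $f \cdot k$ halts first or at the same time, and chooses the disjunct $B_d$, then $k \cdot y$ denies the element of $\{a,b\}$ different from $d$.

The procedure computes $f \cdot k$. If this halts in $s$ steps and chooses the disjunct $B_d$ with the number $u$, it returns $d$, $u$ and
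\[ E = \{ y : \gamma(y) \mbox{ halts in fewer than $s$ steps} \}. \]
This is a finite set which can be computed from $s$.

(1) Suppose that $f \cdot k$ does not halt. Then $k \cdot y$ is defined whenever $\gamma(y)$ is, in particular for every realizer $y$ of $A$. Since $\mu = *$, it is correct to deny either sort. So $k$ realizes $A \to N_a \lor N_b$, and $f \cdot k$ halts after all.

(2) Since $f \cdot k$ halts, $k$ is total. It denies $\gamma(y)$ for $y \in E$. For $y \notin E$ it denies the sort different from $d$, and this is correct because $\mu \in \{*,d\}$. So if no $y \in E$ with $y \Vdash A$ has $\gamma(y) = \mu$, then $k$ realizes $A \to N_a \lor N_b$. In that case $f \cdot k$ realizes $B_a \lor B_b$, and hence $u \Vdash B_d$.
\end{proof}

Note that the second alternative in (2) cannot occur if $\mu = *$.

\section{From realizers to computable tilings}

We will now use the realizer of $H$ to build substitutes for the lines, one after another. The following notions are used to reason about the procedures; the procedures themselves never test for them.

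\begin{definition}
Let $a$ be a sort.
\begin{enumerate}
\item A \emph{name} of sort $a$ is a number $x$ which realizes $p_a$ if $\mu = *$. It is \emph{active} if $\mu = a$ and $x \Vdash p_a$.
\item A \emph{link} between a name $x$ of sort $a$ and a name $u$ of sort $a^+$ is a number which realizes $l_a$ if $\mu = *$, if $x$ is active, and if $u$ is active.
\item A \emph{marker} of sort $a$ is a pair $(x,z)$, where $x$ is a name of sort $a$ and $z$ is a number which realizes $G$ unless $x$ is active.
\end{enumerate}
\end{definition}

If $x$ is a name of sort $a$, then $\K x$ realizes $[a]p_a$ except when $\mu = a$ and $x$ is not active. The point of a marker $(x,z)$ is that we are done as soon as we learn that $x$ is not active, for then we can output $z$.

The first lemma turns finitely many candidates for a realizer of $l_a$ into a single name and a single link.

\begin{lemma}\label{merge}
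There is a procedure ${\rm Merge}(x,L)$ which takes a name $x$ of sort $a$ and a finite set of numbers $L$. It halts if $\mu = *$ and every element of $L$ realizes $l_a$. Whenever it halts, it returns one of the following.
\begin{enumerate}
\item The sort $a$. In this case $x$ is not active, or some element of $L$ does not realize $l_a$.
\item The sort $a^+$. In this case $\mu \neq a^+$, or no element of $L$ realizes $l_a$.
\item A name $u$ of sort $a^+$ and a link between $x$ and $u$. In this case $u$ is active if $\mu = a^+$ and some element of $L$ realizes $l_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $\gamma(y)$ by computing $h_7 \cdot \pair{e,y}$ for all $e \in L$. The value is $a^+$ if all the results deny $a^+$, and $a$ otherwise. By (H7) we have, for every $y \Vdash m_a$:
\begin{itemize}
\item[(i)] if every element of $L$ realizes $l_a$, then $\gamma(y)$ is defined;
\item[(ii)] if every element of $L$ realizes $l_a$ and $\gamma(y) = a$, then $\mu \neq a$;
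\item[(iii)] if some element of $L$ realizes $l_a$ and $\gamma(y) = a^+$, then $\mu \neq a^+$.
\end{itemize}
Let $f$ be an index for $k \mapsto h_8 \cdot \pair{\K x, k}$. It realizes
\[ (m_a \to N_a \lor N_{a^+}) \to N_a \lor p_{a^+} \]
if $\mu = *$, if $x$ is active, and if $\mu = a^+$. Apply Lemma \ref{continuity} to $f$ and $\gamma$, and let $(d,u,E)$ be the result.

If $d = a$, return $a$. To see that (1) holds, suppose that $x$ is active and every element of $L$ realizes $l_a$. Then $\mu = a$, so $u$ does not realize $N_a$. By Lemma \ref{continuity} there is a $y \Vdash m_a$ with $\gamma(y) = a$, which contradicts (ii).

Now suppose that $d = a^+$. By Lemma \ref{continuity}, $u$ is a name of sort $a^+$. By the same lemma and (iii), it is active if $\mu = a^+$ and some element of $L$ realizes $l_a$. Compute $h_6 \cdot \pair{\K x, \K u}$. The argument realizes the premise of (H6) if $\mu = *$, if $x$ is active, and if $u$ is active. There are two possible results.
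\begin{itemize}
\item The disjunct $l_a$, with a number $e$. Then $e$ is a link between $x$ and $u$. Return $u$ and $e$; we have seen that (3) holds.
\item The disjunct $m_a$, with a number $y$. Return $\gamma(y)$. If $x$ is active, then $y \Vdash m_a$, so (1) follows from (ii). If $\mu = a^+$ and some element of $L$ realizes $l_a$, then $u$ is active and again $y \Vdash m_a$, so (2) follows from (iii).
\end{itemize}

Finally, suppose that $\mu = *$ and every element of $L$ realizes $l_a$. Then the application of Lemma \ref{continuity} halts by (i), the call to $h_6$ halts because its argument is a realizer, and the last call to $\gamma$ halts by (i).
\end{proof}

The next lemma uses Merge twice. The first time it makes each candidate produced by (H9) safe to compute with, and the second time it combines the results.

\begin{lemma}\label{successor}
There is a procedure which takes a marker $(x,z)$ of sort $a$ and halts if $\mu = *$. Whenever it halts, it returns either a realizer of $G$, or a marker $(x',z')$ of sort $a^+$ together with a link between $x$ and $x'$.
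\end{lemma}
\begin{proof}
Define $\gamma(y)$ by running ${\rm Merge}(x,\{y\})$. The value is $a$ if this returns the sort $a$, and $a^+$ if it returns anything else. Let $f$ be an index for $k \mapsto h_9 \cdot \pair{\K x, k}$. It realizes
\[ (l_a \to N_a \lor N_{a^+}) \to N_a \lor g_{a^+} \]
if $\mu = *$, if $x$ is active, and if $\mu = a^+$. Apply Lemma \ref{continuity} to $f$ and $\gamma$, and let $(d,u,E)$ be the result. If $\mu = *$, then this halts, because $\gamma$ is then defined on all realizers of $l_a$.

Suppose that $d = a$. If $x$ were active, then $u$ would not realize $N_a$, so there would be a $y \Vdash l_a$ with $\gamma(y) = a$. This contradicts Lemma \ref{merge}(1). So $x$ is not active, and we return $z$.

Now suppose that $d = a^+$. Let $L$ be the finite set of links returned by ${\rm Merge}(x,\{y\})$ for $y \in E$. By the definition of a link:
\begin{itemize}
\item[(i)] if $\mu = *$ or $x$ is active, then every element of $L$ realizes $l_a$.
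\end{itemize}
Let $z'$ be the number which chooses the disjunct $[a^+]g_{a^+}$ of $G$, with $\K u$ as its realizer. We claim:
\begin{itemize}
\item[(ii)] $z'$ realizes $G$, unless $\mu = a^+$ and some element of $L$ realizes $l_a$.
\end{itemize}
Indeed, if $z'$ does not realize $G$, then $\mu \in \{*, a^+\}$ and $u$ does not realize $g_{a^+}$. By Lemma \ref{continuity} we then have $\mu = a^+$, and there is a $y \in E$ with $y \Vdash l_a$ and $\gamma(y) = a^+$. By Lemma \ref{merge}(2), the call ${\rm Merge}(x,\{y\})$ did not return the sort $a^+$. So it returned a name and a link, and the name is active by Lemma \ref{merge}(3). Therefore the link, which belongs to $L$, realizes $l_a$.

Finally, run ${\rm Merge}(x,L)$. By (i), it halts if $\mu = *$.
\begin{itemize}
\item If it returns $a$, then $x$ is not active, by (i) and Lemma \ref{merge}(1). Return $z$.
\item If it returns $a^+$, then $z'$ realizes $G$, by (ii) and Lemma \ref{merge}(2). Return $z'$.
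\item If it returns a name $x'$ and a link, then $(x',z')$ is a marker, by (ii) and Lemma \ref{merge}(3). Return this marker and the link. \qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{valid}
If $\TT$ has no computable tiling, then $\varphi_\TT$ is valid.
\end{proposition}
\begin{proof}
We describe a procedure as in Lemma \ref{escape}. It tries to attach a marker to every line, a link to every two consecutive lines, and a tile to every crossing.

For $a \in \{X_0, Y_0\}$, let $x$ be the realizer of $p_a$ given by (H3), and let $z$ choose the disjunct $N_a$ of $G$, with realizer $0$. If $\mu = a$, then $x$ is active, and otherwise $z$ realizes $G$. So $(x,z)$ is a marker, and we attach it to the unique line of sort $a$. Markers and links for the later lines are obtained by iterating Lemma \ref{successor}. If that lemma ever returns a realizer of $G$, we output it and stop. Let us call a line active if the name in its marker is active.

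Next, suppose that a column $i$ of sort $a$ and a row $j$ of sort $b$ have received names $x$ and $y$. We compute $h_4 \cdot \pair{\K x, \K y}$, which gives a tile $\tau(i,j)$ and a number $c(i,j)$. The only exception is the corner, where we put $\tau(0,0) = t_0$ and take $c(0,0)$ from (H3). If $\mu = *$, or one of the two lines is active, then both $\K x \Vdash [a]p_a$ and $\K y \Vdash [b]p_b$. Hence:
\begin{itemize}
\item[(i)] $c(i,j)$ realizes $c^{\tau(i,j)}_{ab}$ if $\mu = *$, if column $i$ is active, and if row $j$ is active.
\end{itemize}

We carry out these computations for larger and larger squares, and look for two adjacent tiles which violate $R_X$ or $R_Y$. Suppose we find them. Then we have consecutive lines of sorts $a$ and $a^+$, with a link $e$, and a line of sort $b \perp a$ which crosses them in tiles $t$ and $t'$ with $(t,t') \notin R_a$. Let $c$ and $c'$ be the numbers attached to these crossings, and compute
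\[ h_5 \cdot \pair{\K e, \K c, \K c'}. \]
The argument realizes the premise of (H5) if $\mu = *$, by (i) and the definition of a link. It also does so if one of the three lines is active:
\begin{itemize}
\item If it is the line of sort $a$, then $e$ and $c$ are realizers, and the third premise holds vacuously.
\item If it is the line of sort $a^+$, then $e$ and $c'$ are realizers, and the second premise holds vacuously.
\item If it is the line of sort $b$, then $c$ and $c'$ are realizers, and the first premise holds vacuously.
\end{itemize}
The result denies the sort of one of the three lines. If that line were active, then its sort would be $\mu$ and the result would be a realizer, which is impossible. So it is not active, and we output the second component of its marker.

Every output of this procedure realizes $G$. It remains to see that it halts if $\mu = *$. In that case each of the individual computations above halts. So if the procedure ran forever, then $\tau$ would be a total computable function with $\tau(0,0) = t_0$ and without violations. That is, it would be a computable tiling.
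\end{proof}

\section{Conclusion and directions for future research}

Propositions \ref{refutable} and \ref{valid} together give the following.

\begin{theorem}\label{main}
From a tile system $\TT$ one can compute a propositional formula $\varphi_\TT$ which is valid if $\TT$ has no computable tiling, and refutable if it has one.
\end{theorem}

\begin{theorem}\label{hard}
Every realizability logic is $\Pi^0_3$-hard under many-one reductions. In particular, the propositional logic of Kleene's realizability, in each of the senses of Proposition \ref{logics}, is undecidable, is not recursively axiomatisable, and does not have a recursively enumerable complement.
\end{theorem}
\begin{proof}
Let $A$ be a $\Sigma^0_3$ set and $\TT_e$ be as in Proposition \ref{sigma3}. By Theorem \ref{main}, the formula $\varphi_{\TT_e}$ belongs to the logic if and only if $e \notin A$. A $\Pi^0_3$-hard set is not $\Sigma^0_3$, so it is neither $\Sigma^0_1$ nor $\Pi^0_1$.
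\end{proof}

\begin{corollary}
Consider any type theory with a recursively enumerable set of derivable judgements which can be interpreted in $\EFF$, with ${\rm Prop}$ interpreted as its univalent type of propositions. Then there is a propositional formula $\varphi$ such that $\Pi p_1, \ldots, p_k : {\rm Prop}. \, \varphi$ is inhabited in $\EFF$, but not in the type theory.
\end{corollary}
\begin{proof}
The formulas for which the type theory provides an inhabitant form a recursively enumerable subset of the valid formulas, and hence a proper one.
\end{proof}

Although propositional formulas do not mention computations, their logic turns out to depend on what can be computed.

\begin{corollary}
There is a propositional formula which holds in the effective topos, but not in the realizability topos for computability relative to the halting problem.
\end{corollary}
\begin{proof}
By Proposition \ref{sigma3} there is a tile system $\TT$ which has tilings, but no computable ones. So $\varphi_\TT$ is valid. The tilings are the branches of a computable tree with bounded branching, and the leftmost one is computable from the halting problem. The proof of Proposition \ref{refutable} goes through unchanged relative to this oracle, and shows that no index relative to it realizes $\varphi_\TT$ under all valuations.
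\end{proof}

Let me end with some questions which this paper leaves open.
\begin{description}
\item[The exact complexity] By its definition the set of valid formulas is $\Pi^1_1$, and we have shown that it is $\Pi^0_3$-hard. I do not know whether it is arithmetical.
\item[The different definitions] The four logics in Proposition \ref{logics} agree on all the formulas $\varphi_\TT$. Our method does not decide whether they agree on all formulas.
\item[Other notions of realizability] Lemmas \ref{escape} and \ref{continuity} both rely on running two computations in parallel. It would be interesting to know what happens for partial combinatory algebras in which this is impossible, and whether some realizability model of the Calculus of Constructions has a type of propositions whose logic is decidable without being intuitionistic.
\end{description}

\end{document}
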